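\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\usepackage{sectsty}
\sectionfont{\Large\sc\centering}
\subsectionfont{\sc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bb}{\mathbb}
\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}
\newcommand{\ep}{\varepsilon}
\newcommand{\roi}{\mathcal O}
\newcommand{\sHom}{\mathcal Hom}
\newcommand{\sEnd}{\mathcal End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}
\title{The Batyrev--Manin conjecture for moduli of vector bundles\\ via duality on arithmetic surfaces}
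\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We count stable vector bundles of arbitrary rank on a curve of genus at least two over a number field. If the determinant is fixed and has degree prime to the rank, then the very stable locus of the moduli space contains $B^{1+o(1)}$ rational points of anticanonical height at most $B$. This proves the Batyrev--Manin conjecture on the exponent for these Fano varieties, with an explicit exceptional set. The lower bound holds in every non-empty adelic open set.
\end{abstract}

\section{Introduction}
On a projective curve over a finite field, the residue pairing makes the adeles self-dual, and Poisson summation turns this duality into a method of counting. It gives the Riemann--Roch theorem, and it gives Siegel's formula for vector bundles, from which G.~Harder and M.~Narasimhan \cite{HN} computed the number of points on their moduli spaces. For an arithmetic surface the duality is available. M.~Morrow \cite{Morrow} wrote Grothendieck's trace map as a sum of residues and combined it with the self-duality of the adeles of the base, infinite places included. The resulting adelic theory was developed by K.~Sugahara and L.~Weng \cite{SW} and by W.~Czerniawska and P.~Dolce \cite{CD}. In this paper we use the same two dualities to count vector bundles of any rank on an arithmetic surface.

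Let $C$ be a smooth, projective, geometrically connected curve of genus $g\ge2$ over a number field $K$. Let $n\ge2$, let $L$ be a line bundle on $C$ of degree prime to $n$, and let $M$ be the moduli space of stable bundles of rank $n$ and determinant $L$. It is a smooth Fano variety of dimension $(n^2-1)(g-1)$ and Picard number one. A point $x\in M(K)$ spreads out to a bundle on an arithmetic surface. By arithmetic Riemann--Roch, the logarithm of its anticanonical height $H(x)$ is, up to a bounded error, the discriminant $2n\widehat c_2-(n-1)\widehat c_1^{\,2}$ which appears in A.~Moriwaki's arithmetic Bogomolov inequality \cite{Moriwaki}. Our counting problem is therefore a case of the conjecture of V.~Batyrev and Yu.~Manin \cite{BM}, which predicts $B^{1+o(1)}$ points with $H(x)\le B$ on a sufficiently small dense open set.

A bundle $E$ is {\em very stable} if it has no non-zero nilpotent Higgs field $E\to E\otimes\omega_C$. These bundles form a dense open set $M^{\rm vs}\subset M$, by a theorem of G.~Laumon \cite[Prop.~3.5]{Laumon88}. We prove that, for every $\ep>0$,
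\[\#\{x\in M^{\rm vs}(K):H(x)\le B\}\ll_\ep B^{1+\ep}\]
(theorem \ref{thm_upper}), and that, for every non-empty open set $\mc W$ of adelic points of $M$,
\[\#\{x\in M(K)\cap\mc W:H(x)\le B\}\gg_{\ep,\mc W} B^{1-\ep}\]
(theorem \ref{thm_lower}). Hence the conjectured exponent is attained on every dense open subset of $M^{\rm vs}$, and also after removing any thin set. There is no further condition on $K$, $C$ or $n$. We determine the exponent only, and do not prove an asymptotic formula.

Most established cases of the conjecture rely on a large group action or on equations in many variables. The first approach goes back to \cite{FMT}; see \cite{CLT} for vector groups, and \cite{TTT} for recent results on general groups. The variety $M$, however, has only finitely many automorphisms. As for the second approach, when $n=g=2$ the space $M$ is an intersection of two quadrics in $\bb P^5$ \cite{Newstead}. Our result then gives $B^{2+o(1)}$ points of usual height at most $B$, whereas square-root cancellation in the circle method would only give $B^3$; compare \cite{Molla}, where eleven variables are treated. The closest earlier results are geometric. Moduli spaces of bundles on a complex surface have the expected dimension when $c_2$ is large \cite{GL,OGrady}, and the spaces of rational curves on $M$ were studied in \cite{Castravet,MT}. Counting bundles on a surface together with flags is the theme of M.~Kapranov's paper \cite{Kapranov}.

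The upper bound has three steps. Firstly, we choose in each bundle $E$ a flag $E_1\subset\dots\subset E_n=E$, with quotients $A_i$, such that the lattices
\[\Hom(E_{i-1},A_i\otimes\omega_C)\]
have no very short vectors. This reduction theory occupies section \ref{sec_reduction}. The condition on the lattices is in the spirit of E.~Peyre's notion of freeness \cite{Peyre17}, and the flags vary in Laumon's compactification \cite{Laumon90}. Secondly, we show that when $E$ is very stable the flag has essentially no greater height than $E$ itself.

Thirdly, in section \ref{sec_upper}, we count flagged bundles. The trace map identifies the lattices above with the Fourier duals of the groups $\Ext^1(A_i,E_{i-1})$, so Poisson summation bounds the number of extensions by an adelic volume. As in Siegel's formula, automorphisms are dealt with by integrating over an adelic quotient. All places are treated alike, which avoids any separate analysis of flags degenerating at infinity. We use duality in its coherent form and do not need explicit formulae for residues.

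Section \ref{sec_lower} proves the lower bound. We apply Serre's construction to the ideal sheaf of a single closed point of the arithmetic surface. A variant of T.~Ekedahl's sieve \cite{Ekedahl} makes the resulting bundle stable on every good fibre, and the closed point can then be recovered from the bundle.

\subsection{Notation}
We put $d=[K:\bb Q]$. The ring of adeles is $\bb A$, and $|\cdot|_v$ is the module of $K_v$. We write $\omega=\omega_C$ and fix a non-zero $\alpha\in H^0(C,\omega)$. Tensor signs are often dropped, as in $E\omega^k$. The projection $C\times W\to W$ is always called $\pi$. Families of sheaves on $C\times W$ are written in script letters and their fibres in roman letters.

Heights denoted $h$ are logarithmic and relative to $K$. On $M$ we take $h=\log H$; on any other projective scheme $h$ is a non-negative height for some ample line bundle. The parameter $T$ plays the role of $\log B$. Implied constants may depend on $\ep$ and on all fixed geometric data, but never on $T$ or on the point being considered.

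\section{Adelic norms on cohomology}\label{sec_norms}
We collect here what is needed from the geometry of numbers and the theory of heights, in a form which allows cohomology to jump in families.

\subsection{Adelic vector spaces}
An {\em adelic space} is a finite-dimensional $K$-vector space $V$ with a norm $\|\cdot\|_v$ on each $V\otimes K_v$. At a finite place the norm is the one attached to a lattice, and for almost all $v$ this lattice is spanned by one fixed basis of $V$. At an infinite place it is the $[K_v:\bb R]$-th power of an ordinary norm. Subspaces, quotients and duals inherit norms. For $s\ne0$ put $h(s)=\sum_v\log\|s\|_v$. Let $\deg V$ be the logarithm of the volume of the unit ball in $V(\bb A)$, where $V(\bb A)/V$ has volume one.

The following standard facts hold up to errors depending only on $K$ and $\dim V$. The degree is additive in exact sequences and changes sign under duality. A line spanned by $s$ has degree $-h(s)$. A norm-decreasing bijection $V\to V'$ gives $\deg V\le\deg V'$. Finally, Minkowski's theorem states that
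\begin{equation}\label{minkowski}
\min_{s\ne0}h(s)\le-\frac{\deg V}{\dim V}+O(1).
\end{equation}

\begin{lemma}\label{lem_poisson}
Let $V_0\subseteq V$ have codimension $\rho$, and let $\eta\ge0$. Suppose that $\rho\,h(\varphi)\ge-\eta$ for every non-zero linear form $\varphi$ on $V$ which kills $V_0$. Then, for fixed positive constants $c_v$ which are almost all equal to $1$,
\[\int_{V_0(\bb A)/V_0}\#\{e\in V:\|e+u\|_v\le c_v\mbox{ for all }v\}\,du\ll\exp(\deg V+\eta).\]
\end{lemma}
\begin{proof}
After rescaling the norms we may suppose that $c_v=1$. Put $\overline V=V/V_0$. The integral unfolds to the sum, over $\bar e\in\overline V$, of the volume of the set of $u\in V_0(\bb A)$ for which $e+u$ is in the unit ball. Each volume is $\ll\exp(\deg V_0)$, and it vanishes unless $\bar e$ is in the unit ball of $\overline V$.

By Poisson summation (see also \cite{GS}), the number of such $\bar e$ is $\ll\exp(\deg\overline V)$ times the number of points of $\overline V^\vee$ in a fixed multiple of its unit ball. If $\rho>0$, these points lie in a real space of dimension $\rho d$, and by hypothesis their mutual distances are $\gg e^{-\eta/\rho d}$. So there are $\ll e^\eta$ of them.
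\end{proof}

\subsection{Families of sheaves}
Let $W$ be a quasi-projective $K$-scheme. Every vector bundle on $W$ will carry an adelic metric: a continuous family of norms over each $W(K_v)$, given by an integral model for almost all $v$. Fibres at $K$-points are then adelic spaces. We write $\|s\|\lesssim\|s'\|$ if $\|s\|_v\le c_v\|s'\|_v$ for all $v$, with uniform constants $c_v$ which are almost all equal to $1$. Norms are {\em equivalent} if this holds in both directions. Over a compact subset of $W(\bb A)$ any two adelic metrics are equivalent. If $W$ is projective then $W(\bb A)$ is compact, and the degree of the fibre of a vector bundle is a Weil height for its determinant.

A {\em linear family} over $W$ is the scheme-theoretic kernel $\mathbf H\subseteq F^0$ of a morphism $F^0\to F^1$ of vector bundles. Its fibres are given the norms of $F^0$. If $\mc F$ is a coherent sheaf on $C\times W$, flat over $W$, then $R\pi_*\mc F$ is represented by such a complex $F^0\to F^1$, compatibly with base change. So the spaces $H^0(C,F)$ form a linear family. The quotient of a linear family by a subbundle of $F^0$ which it contains is again a linear family.

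\begin{lemma}\label{lem_norms}
Let $W$ be projective and let $f:\mathbf H\to\mathbf H'$ be a linear morphism of linear families. Then $\|f(s)\|\lesssim\|s\|$. If $f$ is injective on every geometric fibre, then also $\|s\|\lesssim\|f(s)\|$. A bilinear morphism satisfies $\|f(s,s')\|\lesssim\|s\|\,\|s'\|$.
\end{lemma}
\begin{proof}
On the projective scheme $\bb P(\mathbf H)$ of lines in $\mathbf H$, the map $f$ defines a morphism of vector bundles $\roi(-1)\to F'^0$. It is bounded at each place by compactness, and it is integral at almost all places. Under the injectivity hypothesis it vanishes nowhere, so it identifies $\roi(-1)$ with a subbundle, whose two metrics are equivalent. For a bilinear map, argue on $\bb P(\mathbf H_1)\times_W\bb P(\mathbf H_2)$.
\end{proof}

For flat families $\mc F,\mc G$ over a projective $W$, let $\langle F,G\rangle$ denote the height of a point of $W(K)$ with respect to $\det R\pi_*R\sHom(\mc F,\mc G)$. Up to $O(1)$, this symbol is additive in exact sequences of families, in each variable.

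\subsection{The moduli space}
We refer to \cite{HL,Ramanan} for the basic properties of $M$. Put $\chi=\deg L-n(g-1)$. If $\mc U$ is a family of bundles with determinant $L$ on each fibre, scalars act on the line bundles
\[\Lambda_1=\det R\pi_*\mc U,\qquad\Lambda_2=\pi_*(\det\mc U\otimes L^{-1})\]
with the coprime weights $\chi$ and $n$. Hence there is a universal bundle $\mc U$ on $C\times M$ defined over $K$. The tangent bundle of $M$ is $R^1\pi_*$ of the trace-free endomorphisms of $\mc U$. So, if $E$ is the fibre of $\mc U$ at $x\in M(K)$,
\begin{equation}\label{height}
h(x)=-\langle E,E\rangle+O(1).
\end{equation}
By Grothendieck--Riemann--Roch,
\begin{equation}\label{canonical}
\omega_M^{-1}=\Lambda_1^{-2n}\otimes\Lambda_2^{2\chi}\quad\mbox{in }\Pic(M)\otimes\bb Q.
\end{equation}

\section{Reduction along flags}\label{sec_reduction}
A {\em type} is a sequence of integers $a_n,\dots,a_2$. It determines a tower of projective schemes as follows. Put $W_n=M$ and $\mc E_n=\mc U$. Given a vector bundle $\mc E_i$ of rank $i$ on $C\times W_i$, let $W_{i-1}\to W_i$ be the relative Quot scheme of its quotients of rank one and degree $a_i$, with universal sequence
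\[0\to\mc E_{i-1}\to\mc E_i\to\mc A_i\to0.\]
The kernel $\mc E_{i-1}$ is again a vector bundle, whereas the fibres of $\mc A_i$ may have torsion. Put $Q=W_1$ and $\mc A_1=\mc E_1$, and pull all these families back to $Q$. For $y\in Q(K)$ and $2\le i\le n$, we have adelic spaces
\[D_i=\Hom(E_{i-1},A_i\omega),\qquad\rho_i=\dim D_i.\]
The main result of this section is the following:

\begin{theorem}\label{thm_reduction}
Let $\ep>0$. There are finitely many types and a constant $c$ with the following property. If $T\ge c$, then every $x\in M(K)$ with $h(x)\le T$ lifts, for one of these types, to a point $y\in Q(K)$ such that
\begin{itemize}
\item[(R1)] all the $A_i$ are line bundles;
\item[(R2)] $h(y)\le cT$;
\item[(R3)] $\rho_i\,h(\varphi)\ge-\ep T$ for $2\le i\le n$ and all non-zero $\varphi\in D_i$.
\end{itemize}
\end{theorem}

Such a point $y$ will be called {\em reduced}. We build it one quotient at a time. So let $W$ be projective, and let $\mc E$ be a vector bundle on $C\times W$ whose fibres have rank $i\ge2$ and constant degree. For $k$ at least some $k_0\ge1$, the sheaf $\pi_*(\mc E^\vee\omega^k)$ is a vector bundle compatible with base change, of rank $r_k>0$, and $r_k\ll k$. For $w\in W(K)$, let $m_k(w)$ be the least height of a non-zero vector in its fibre $\Hom(E,\omega^k)$.

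\begin{lemma}\label{lem_pigeon}
Let $c,\ep'>0$. There is a finite set of integers $k\ge k_0$ such that, if $T$ is large and $h(w)\le cT$, then one of them satisfies
\[|m_k(w)|\ll T,\qquad r_{k+2}\bigl(m_k(w)-m_{k+2}(w)\bigr)\le\ep'T.\]
\end{lemma}
\begin{proof}
We first show that $|m_k(w)|\le c'T+O_k(1)$, where $c'$ does not depend on $k$. Choose $k_1$ and a line bundle $\Lambda$ on $W$ such that $\mc E\otimes(\omega^{k_1}\boxtimes\Lambda)$ is generated by $l$ global sections. Dualising embeds $\pi_*(\mc E^\vee\omega^k)$ in $H^0(\omega^{k+k_1})^l\otimes\Lambda$. Therefore $m_k(w)\ge-h_\Lambda(w)-O_k(1)$.

Next choose $\Lambda'$ such that $\pi_*(\mc E^\vee\omega^{k_0})\otimes\Lambda'$ is generated by finitely many sections. One of them is non-zero at $w$, so $m_{k_0}(w)\le h_{\Lambda'}(w)+O(1)$. Multiplication by $\alpha^{k-k_0}$ gives $m_k(w)\le m_{k_0}(w)+O_k(1)$. This proves the claim.

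Since $r_k\ll k$, we may choose $J$ with $\sum_{j=1}^J\ep'/r_{k_0+2j}>2c'+1$. If the second inequality failed for each of $k=k_0,k_0+2,\dots,k_0+2J-2$, then summing would give $m_{k_0}(w)-m_{k_0+2J}(w)>(2c'+1)T$. This is impossible for large $T$.
\end{proof}

Now fix $k\ge k_0$. A non-zero map $\sigma:E\to\omega^k$ has a kernel $E'$ and an image $A$. The latter is a line bundle, and its degree lies between $-k_1(2g-2)$ and $k(2g-2)$. So $\sigma$ defines a $K$-point $w'$ on one of finitely many relative Quot schemes $W'\to W$.

\begin{lemma}\label{lem_step}
We have $h(w')\ll h(w)+|h(\sigma)|+1$ and $\dim\Hom(E',A\omega)\le r_{k+2}$. Every non-zero $\varphi\in\Hom(E',A\omega)$ satisfies
\[h(\varphi)\ge(3g-2)\bigl(m_{k+2}(w)-h(\sigma)\bigr)-O(1).\]
\end{lemma}
\begin{proof}
The projective bundle of lines in $\pi_*(\mc E^\vee\omega^k)$ has a finite stratification on whose strata $(w,[\sigma])\mapsto w'$ is a morphism. The height of $(w,[\sigma])$ with respect to $\roi(1)$ is $h(\sigma)$. This gives the first assertion.

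Let $0\to\mc E'\to\mc E\to\mc A\to0$ be the universal sequence on $C\times W'$, and put $\mc L=\det\mc E\otimes(\det\mc E')^{-1}$. In terms of a local frame $e_1,\dots,e_{i-1}$ of $\mc E'$, define $\tau:\mc E\to\mc L$ by
\[\tau(u)=\frac{u\wedge e_1\wedge\dots\wedge e_{i-1}}{e_1\wedge\dots\wedge e_{i-1}}.\]
It is non-zero on every geometric fibre. Hence $\mc G=\mc E^\vee\mc L/\roi\tau$ is flat over $W'$.

We differentiate $\tau$ with respect to the inclusion of $\mc E'$. For a local map $\psi:\mc E'\to\mc E$, put
\[\dot\tau(\psi)(u)=\sum_j\frac{u\wedge e_1\wedge\dots\wedge\psi(e_j)\wedge\dots\wedge e_{i-1}}{e_1\wedge\dots\wedge e_{i-1}}.\]
If $\psi$ takes values in $\mc E'$, then $\dot\tau(\psi)=\operatorname{tr}(\psi)\tau$. We therefore obtain a morphism $\dot\tau:\sHom(\mc E',\mc A)\to\mc G$ over the whole of $C\times W'$. At $w'$, the map $\tau$ identifies $A$ with the fibre of $\mc L$, and $G=\sHom(E',A)$. The restriction of $\dot\tau(\psi)$ to $E'$ is $-\tau\psi$, so $\dot\tau$ is an isomorphism at $w'$. Thus $\varphi\mapsto\alpha\dot\tau(\varphi)$ embeds $\Hom(E',A\omega)$ in $H^0(G\omega^2)$. By lemma \ref{lem_norms}, it increases heights by at most $O(1)$.

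Since $H^1(\omega^2)=0$, the morphism of linear families
\[H^0(\mc E^\vee\mc L\omega^2)/H^0(\omega^2)\tau\longrightarrow H^0(\mc G\omega^2)\]
is bijective on geometric fibres. The norms on its two sides are therefore equivalent. Moreover $\dim\Hom(E',A\omega)\le h^0(E^\vee A\omega^2)\le r_{k+2}$.

Let $V\subseteq\Hom(E,A\omega^2)$ be the inverse image of the line spanned by $\alpha\dot\tau(\varphi)$. Its subspace $H^0(\omega^2)\tau$ has dimension $3g-3$ and degree $O(1)$, again by lemma \ref{lem_norms}. Hence $\dim V=3g-2$ and $\deg V\ge-h(\varphi)-O(1)$. By (\ref{minkowski}), there is a non-zero $\psi\in V$ with
\[h(\psi)\le\frac{h(\varphi)}{3g-2}+O(1).\]
Write $\sigma=\bar\sigma\tau$. Composition with $\tau$ is fibrewise injective on the linear family $\Hom(\mc L,\omega^k)$, so $h(\bar\sigma)=h(\sigma)+O(1)$. Then $\bar\sigma\psi$ is a non-zero element of $\Hom(E,\omega^{k+2})$, of height at most $h(\sigma)+h(\psi)+O(1)$. Comparing with $m_{k+2}(w)$ finishes the proof.
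\end{proof}

\begin{proof}[Proof of theorem \ref{thm_reduction}]
Suppose that $x$ has been lifted to a point $w$ on one of finitely many schemes $W_i$, with $h(w)\ll T$. Choose $k$ by lemma \ref{lem_pigeon}, with $\ep'=\ep/3g$, and choose $\sigma$ with $h(\sigma)=m_k(w)$. Lemma \ref{lem_step} gives a lift $w'$ to one of finitely many schemes $W_{i-1}$, with $h(w')\ll T$ and with $A_i$ a line bundle. It also gives $\rho_i\le r_{k+2}$ and
\[\rho_i\,h(\varphi)\ge-(3g-2)\ep'T-O(1)\ge-\ep T\]
for large $T$ and all non-zero $\varphi\in D_i$. Now descend from $i=n$ to $i=2$.
\end{proof}

The height which will govern the count of flags is
\[b(y)=-\sum_{i=1}^n\langle A_i,E_i\rangle.\]
The next comparison is the only place where very stability is used.

\begin{proposition}\label{prop_compare}
If $y$ is reduced and its image $x$ is very stable, then $b(y)\le h(x)+(n-1)\ep T+O(1)$.
\end{proposition}
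\begin{proof}
Write $\mc E=\mc E_n$. Additivity and (\ref{height}) give
\[b(y)=h(x)+\sum_{j=1}^{n-1}\langle E_j,A_{j+1}\rangle+O(1).\]
Let $\mc T$ be the sheaf on $C\times Q$ of tuples $(\varphi_i:\mc E_i\to\mc E/\mc E_i)_{1\le i<n}$ such that $\varphi_{i+1}|_{\mc E_i}\equiv\varphi_i$ modulo $\mc E_{i+1}$ for $i<n-1$. Let $\mc T_j$ be the subsheaf on which $\varphi_i=0$ for all $i>j$. Since the $\mc E_i$ are locally free, there are exact sequences
\[0\to\mc T_{j-1}\to\mc T_j\to\sHom(\mc E_j,\mc A_{j+1})\to0,\]
and these also hold after any base change. So the $\mc T_j$ are flat and commute with base change. Represent $R\pi_*\mc T$ by $F^0\to F^1$. The sum which we must bound is $\deg F^0_y-\deg F^1_y+O(1)$.

By (R1), the fibre $\mc T_y$ is the quotient of $\sEnd(E)$ by the endomorphisms preserving the flag. Its dual under the trace form consists of those endomorphisms which send each $E_i$ into $E_{i-1}$. By Serre duality, $H^1(\mc T_y)^\vee$ is therefore a space of nilpotent Higgs fields, so it vanishes. Thus $F^0_y\to F^1_y$ is surjective. It is also bounded, whence
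\[\deg F^0_y-\deg F^1_y\le\deg H^0(\mc T_y)+O(1).\]

By lemma \ref{lem_norms}, the norms on $H^0(\mc T_{j,y})$ are equivalent to those induced from $H^0(\mc T_y)$. Multiplication by $\alpha$ gives a bounded injection of $H^0(\mc T_{j,y})/H^0(\mc T_{j-1,y})$ into $D_{j+1}$. If this quotient is non-zero, then its dimension is at most $\rho_{j+1}$, and by (R3) its non-zero vectors have height at least $-\ep T/\rho_{j+1}-O(1)$. By (\ref{minkowski}) its degree is at most $\ep T+O(1)$. Summing over $j$ proves the result.
\end{proof}

\section{Upper bound via duality and Poisson summation}\label{sec_upper}
We now count the reduced flags, and so obtain:

\begin{theorem}\label{thm_upper}
For every $\ep>0$, the number of $x\in M^{\rm vs}(K)$ with $H(x)\le B$ is $O_\ep(B^{1+\ep})$.
\end{theorem}

We use the following construction. Suppose that an algebraic group $G$ acts on a variety $R$, and that $\mc V$ is an equivariant vector bundle. For $\gamma\in G(\bb A)$ and $\xi\in R(K)$, let $\mc V(\gamma,\xi)$ be the fibre at $\xi$, with the norms $s\mapsto\|\gamma_vs\|_v$. If $\gamma_0\in G(K)$, then replacing $(\gamma,\xi)$ by $(\gamma\gamma_0^{-1},\gamma_0\xi)$ gives an isomorphic adelic space.

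\subsection{Sheaves of rank one}\label{ss_rank_one}
Fix a degree $a$ and put $N=a+1-g$. Let $R$ be the open part of the Quot scheme consisting of sequences
\[0\to\mc K\to\roi_C^N\to A\to0\]
in which $A$ has rank one and degree $a$, and the second map is bijective on $H^0$. Then $H^1(A)=0$. The group $G=GL_N$ acts on $R$, and scalars act trivially.

The space $\Ext^1(\mc K,A)$ is a quotient of $H^1(A)^N=0$, so $R$ is smooth. The differential of $\det:R\to\Pic^a$ is the composite $\Hom(\mc K,A)\to\Ext^1(A,A)\to H^1(\roi_C)$. It is surjective because $A$ has rank one. Thus $\det$ is smooth, of relative dimension $N^2-1$. Let $\mc J$ be its relative tangent bundle, and put $j(\gamma,\xi)=\deg\mc J(\gamma,\xi)$.

Fix a compact set $\Omega\subset R(\bb A)$ and a constant $c$. Say that $(\gamma,\xi)$ is {\em bounded} if $\gamma\xi\in\Omega$, the sheaf $A$ of $\xi$ is a line bundle, and each of
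\[h([A]),\qquad\bigl|\log|\det\gamma|\bigr|,\qquad j(\gamma,\xi)\]
is at most $cT$.

\begin{lemma}\label{lem_rank_one}
For every $\ep>0$,
\[\int_{G(\bb A)/G(K)}\ \sum_{\xi:\ (\gamma,\xi)\ {\rm bounded}}e^{-j(\gamma,\xi)}\,d\gamma\ll e^{2\ep T}.\]
\end{lemma}
\begin{proof}
By the Mordell--Weil theorem and the theory of the N\'eron--Tate height, only $T^{O(1)}$ line bundles $A$ occur. Each gives a single $G(K)$-orbit, with stabiliser $K^\times$. We fix $\xi$ in this orbit and unfold. The condition on $\det\gamma$ restricts the integration over the centre to a set of measure $O(T)$. With $\delta=\ep/c$, we have $e^{-j}\le e^{\ep T}e^{-(1+\delta)j}$. So it suffices to bound
\begin{equation}\label{orbital}
\int_{\{\gamma\in PGL_N(\bb A):\ \gamma\xi\in\Omega\}}e^{-(1+\delta)j(\gamma,\xi)}\,d\gamma
\end{equation}
independently of $A$.

Choose a generator of $\det\mf{pgl}_N$. It defines Haar measures $d\gamma_v$, whose product converges. Through the infinitesimal action it also defines an invariant section $\vartheta$ of $\det\mc J$. This section is non-zero exactly where the sheaf has only scalar endomorphisms, that is, where it is a line bundle. On the domain of integration,
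\[e^{-j(\gamma,\xi)}\asymp\prod_v\|\vartheta(\gamma_v\xi)\|_v.\]
The orbit map embeds $PGL_N$ as an open subset of the fibre $R_A=\det^{-1}([A])$. It identifies $\|\vartheta(\gamma_v\xi)\|_v\,d\gamma_v$ with the measure $\mu_v$ on $R_A(K_v)$ defined by the metric on $\det\mc J$. We may assume that $\Omega=\prod\Omega_v$. Then (\ref{orbital}) is
\[\ll\prod_v\int_{\Omega_v\cap R_A(K_v)}\|\vartheta\|_v^\delta\,d\mu_v.\]
Each factor is bounded independently of $A$, since $\Omega_v$ is compact and $\det$ is a submersion.

Outside a finite set of places independent of $A$, the curve has good reduction, $R\to\Pic^a$ has a smooth model with the same modular description, and $\Omega_v$ consists of integral points. Let $\bb F_q$ be the residue field at such a place. Each $\bb F_q$-point of the reduction of $R_A$ accounts for measure $q^{1-N^2}$. Exactly $|PGL_N(\bb F_q)|\le q^{N^2-1}$ of these points, at most, are line bundles, and above them $\|\vartheta\|_v\le1$. Above the other points $\|\vartheta\|_v\le q^{-1}$.

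The sheaf at one of these other points is $\bar A(-D)\oplus F$, where $F$ is a torsion sheaf with divisor $D$ and of length $\ell$, with $1\le\ell\le N$. There are $O(q^\ell)$ choices for $F$, and $|\Aut F|\ge(q/2)^\ell$. The direct sum has $(q-1)q^\ell|\Aut F|$ automorphisms, and it accounts for at most $|GL_N(\bb F_q)|$ divided by this number of points. So there are $O(q^{N^2-2})$ such points in all. The local factor is therefore at most $1+O(q^{-1-\delta})$, and the product converges.
\end{proof}

\subsection{Flags with bases}
Fix a type. After twisting $\mc U$ by a power of $\omega$, which does not affect $b$ or the $D_i$, we may assume that all geometric fibres of the $\mc A_i$ are globally generated and have no $H^1$. Let $N_i$, $R_i$, $G_i$, $\mc K_i$, $\mc J_i$, $j_i$ be the objects of section \ref{ss_rank_one} for the degree of $\mc A_i$.

Let $Z_i$ parametrise flags of sheaves $E_1\subset\dots\subset E_i$ whose successive quotients occur in $R_1,\dots,R_i$, together with a basis of $H^0(E_i)$ adapted to the subspaces $H^0(E_1)\subset\dots\subset H^0(E_i)$. Then $Z_1=R_1$, and $Z_i$ is the total space of the vector bundle
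\[\mc V_i=\pi_*\sHom(\mc K_i,\mc E_{i-1})\quad\mbox{over }Z_{i-1}\times R_i.\]
Indeed, the last $N_i$ basis vectors give a map $\roi^{N_i}\to E_i$, which restricts to a map $\mc K_i\to E_{i-1}$. Conversely, $E_i$ is recovered from this map as a pushout. The sheaf $\mc V_i$ is a vector bundle because $H^1(E_{i-1})=0$.

The group $P_i$ of block upper triangular matrices acts on $Z_i$ by change of basis. We have
\[P_i=(P_{i-1}\times G_i)\ltimes U_i,\qquad U_i=\Hom(K^{N_i},K^{N_1+\dots+N_{i-1}}).\]
The first factor acts linearly on $\mc V_i$. The vector group $U_i$ acts on each fibre of $\mc V_i$ by translations, through the map $\partial$ in the exact sequence
\begin{equation}\label{ext}
U_i=\Hom(\roi^{N_i},E_{i-1})\xrightarrow{\ \partial\ }\Hom(\mc K_i,E_{i-1})\to\Ext^1(A_i,E_{i-1})\to0.
\end{equation}
For $(\gamma,\xi)\in P_n(\bb A)\times Z_n(K)$, put $\nu_i=\deg\mc V_i(\gamma,\xi)$ for $i\ge2$, and put $\nu_1=0$. Let $\Delta(\gamma)=|\det\operatorname{Ad}(\gamma)|$ be the modulus character of $P_n(\bb A)$. If $d\gamma$ is a left Haar measure, then $\Delta(\gamma)\,d\gamma$ is a right Haar measure.

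Let $\widetilde Q\to Q$ be the $P_n$-torsor of adapted bases of $\pi_*\mc E_n$. It maps equivariantly to $Z_n$. The bundles $\mc V_i$ and $\mc J_i$, being equivariant, descend from $\widetilde Q$ to $Q$. Since $Q$ is projective and the torsor is Zariski locally trivial, some compact set $\widetilde\Omega\subset\widetilde Q(\bb A)$ maps onto $Q(\bb A)$. Fix a compact neighbourhood $\Omega_P$ of $1$ in $P_n(\bb A)$, and let $\Omega\subset Z_n(\bb A)$ be the image of $\Omega_P\widetilde\Omega$.

For $y\in Q(K)$, choose a lift $\tilde y\in\widetilde Q(K)$ and an element $\gamma_y\in P_n(\bb A)$ with $\gamma_y\tilde y\in\widetilde\Omega$. Let $\xi_y\in Z_n(K)$ be the image of $\tilde y$.

\begin{lemma}\label{lem_admissible}
Suppose that $y$ is reduced and $\gamma\in\Omega_P\gamma_y$. Then $(\gamma,\xi_y)$ has the following properties, with constants independent of $y$ and $T$:
\begin{itemize}
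\item[(a)] $\gamma\xi_y\in\Omega$;
\item[(b)] its image in each $G_i(\bb A)\times R_i(K)$ is bounded, in the sense of section \ref{ss_rank_one};
\item[(c)] for $i\ge2$, every non-zero linear form $\varphi$ on $\mc V_i(\gamma,\xi_y)$ which kills $\partial U_i$ satisfies $\rho_i\,h(\varphi)\ge-\ep T-O(1)$, and $\rho_i$ is the codimension of $\partial U_i$.
\end{itemize}
Moreover,
\begin{equation}\label{weight}
b(y)=\sum_i(\nu_i+j_i)+\log\Delta(\gamma)+O(1).
\end{equation}
\end{lemma}
\begin{proof}
Property (a) holds by construction. An equivariant bundle on $Z_n$ has two metrics after pull-back to $\widetilde Q$, one from $Z_n$ and one from $Q$, and they are equivalent over $\Omega_P\widetilde\Omega$. So the norms defined by $(\gamma,\xi_y)$ are equivalent to those on the fibre at $y$. In particular $j_i$ and $\deg H^0(A_i)=-\log|\det\gamma_i|+O(1)$ are heights of $y$, up to $O(1)$. Together with (R1) and (R2), this proves (b).

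For (c), let $e:\mc K_i\to E_{i-1}$ and $\varphi:E_{i-1}\to A_i\omega$. Composing $\varphi$ with the class of $e$ in (\ref{ext}) gives an element of $H^1(\sEnd(E_{i-1})\otimes\omega)$. Take its trace in $H^1(\omega)$, and then apply Grothendieck's trace map. This pairing is defined over any base, so it gives a morphism from the linear family of the spaces $D_i$ to $\mc V_i^\vee$. By Serre duality, on every geometric fibre it is an isomorphism onto the annihilator of $\partial U_i$. Lemma \ref{lem_norms} and (R3) now give (c).

Finally, the presentation of $A_i$ shows that
\[-\langle A_i,E_i\rangle=\deg\Hom(\mc K_i,E_i)-\deg\Hom(H^0(A_i),H^0(E_i))+O(1).\]
The first space is the fibre of a bundle which is filtered with quotients $\mc V_i$, $\mc J_i$ and the constant bundle $H^1(\roi_C)$. So its degree is $\nu_i+j_i+O(1)$. The second spaces, as $i$ varies, are the graded pieces of the Lie algebra of $P_n$, with the norms $u\mapsto\|\gamma_vu\gamma_v^{-1}\|_v$. Their total degree is therefore $-\log\Delta(\gamma)+O(1)$. This proves (\ref{weight}).
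\end{proof}

\subsection{The mass inequality}
\begin{proposition}\label{prop_mass}
For a fixed type, the number of reduced $y\in Q(K)$ with $b(y)\le T'$ is $\ll\exp(T'+3n\ep T)$, uniformly in $T'$.
\end{proposition}
\begin{proof}
Call $(\gamma,\xi)\in P_i(\bb A)\times Z_i(K)$ {\em admissible} if $\gamma\xi$ lies in the image of $\Omega$ in $Z_i(\bb A)$, and if (b) and (c) hold, with the constants of lemma \ref{lem_admissible}, for all indices up to $i$. Here $\rho_i$ denotes the codimension of $\partial U_i$. Admissibility is invariant under $P_i(K)$. Using left Haar measures, put
\[I_i=\int_{P_i(\bb A)/P_i(K)}\ \sum_{\xi:\ (\gamma,\xi)\ {\rm admissible}}\exp\Bigl(-\sum_{l\le i}(\nu_l+j_l)\Bigr)\,d\gamma.\]

A stable bundle has only scalar automorphisms. Hence distinct points $y$ give distinct orbits $P_n(K)\xi_y$, each with stabiliser $K^\times$. Unfold the contribution of this orbit to $I_n$, and keep only the image of $\Omega_P\gamma_y$ in $P_n(\bb A)/K^\times$. There, by (\ref{weight}), the integrand is $\gg e^{-b(y)}\Delta(\gamma)$. The measure $\Delta(\gamma)\,d\gamma$ is right invariant, so the contribution is $\gg e^{-b(y)}$. The number to be estimated is therefore $\ll e^{T'}I_n$.

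We bound $I_i$ by induction. Write $\gamma=\gamma'u$, with $\gamma'\in(P_{i-1}\times G_i)(\bb A)$ and $u\in U_i(\bb A)$, so that $d\gamma=d\gamma'\,du$. Write $\xi=(\xi',e)$, with $\xi'\in(Z_{i-1}\times R_i)(K)$ and $e$ in the fibre of $\mc V_i$. The integrand and conditions (b), (c) depend only on $(\gamma',\xi')$. The condition on $\gamma\xi$ implies that $e+\partial u$ lies in a fixed multiple of the unit ball of $\mc V_i(\gamma',\xi')$.

The map $\partial$ sends the probability measure on $U_i(\bb A)/U_i(K)$ to that on the corresponding quotient of its image. By (c) and lemma \ref{lem_poisson}, summing over $e$ and integrating over $u$ therefore gives $\ll\exp(\nu_i+\ep T)$. The factor $e^{\nu_i}$ cancels with the factor $e^{-\nu_i}$ in the integrand. What remains is at most the product of $I_{i-1}$ and the integral of lemma \ref{lem_rank_one} for $R_i$. Thus $I_i\ll e^{3\ep T}I_{i-1}$. The same lemma gives $I_1\ll e^{2\ep T}$, so $I_n\ll e^{3n\ep T}$.
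\end{proof}

\begin{proof}[Proof of theorem \ref{thm_upper}]
Put $T=\log B$. By theorem \ref{thm_reduction} and proposition \ref{prop_compare}, every very stable $x$ with $h(x)\le T$ lifts to a reduced point $y$, of one of finitely many types, with $b(y)\le T+n\ep T+O(1)$. By proposition \ref{prop_mass} there are $\ll B^{1+4n\ep}$ such points. Since $\ep$ is arbitrary, the theorem follows.
\end{proof}

\begin{remark}
In general some closed set must be removed. If $n=2$ and $\deg L=1$, then the non-split extensions of $L$ by $\roi_C$ form a space $\bb P^{g-1}\subset M$ on which $\omega_M^{-1}$ restricts to $\roi(2)$. It contains $\asymp B^{g/2}$ points of height at most $B$.
\end{remark}

\section{Lower bound via closed points of the surface}\label{sec_lower}
This section does not depend on the previous two. Its aim is the following:

\begin{theorem}\label{thm_lower}
Let $\mc W\subseteq M(\bb A)$ be open and non-empty, and let $\ep>0$. For all large $B$, at least $B^{1-\ep}$ points $x\in M(K)\cap\mc W$ satisfy $H(x)\le B$.
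\end{theorem}

Twisting by a power of $\omega$, we may take $\deg L$ as large as we like; its size will be fixed at the end. Put $r=h^0(L)$ and $r'=h^0(L\omega)=r+2g-2$. Each $e$ in the affine space
\[Y=\Ext^1(L,\roi_C^{n-1})=\bigl(H^0(L\omega)^\vee\bigr)^{n-1}\]
defines an extension $E_e$. Let $Y^{\rm s}$ be the open set where $E_e$ is stable, and let $f:Y^{\rm s}\to M$ be the classifying map. It is invariant under scaling $e$.

\begin{lemma}\label{lem_geometry}
If $\deg L$ is large, then:
\begin{itemize}
\item[(i)] $f$ is surjective on $K_v$-points, for every $v$;
\item[(ii)] $Y\setminus Y^{\rm s}$ has codimension at least two;
\item[(iii)] for every geometric point $z$ of $C$, some extension of $L(-z)\oplus\roi_z$ by $\roi_C^{n-1}$ is a stable bundle.
\end{itemize}
\end{lemma}
\begin{proof}
We may assume that $E(-z)$ and $E$ are globally generated, for all stable $E$ and all $z$. A general section of a globally generated bundle of rank at least two on a curve vanishes nowhere. So $n-1$ general sections of $E$ span a trivial subbundle, which proves (i). For (iii), first choose a subbundle $\roi(z)\subset E$. Then choose $n-2$ sections of $E$ which span a trivial subbundle of $E/\roi(z)$. The cokernel of the resulting map $\roi^{n-1}\to E$ is $L(-z)\oplus\roi_z$.

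The open part of $Y$ where $H^1(E_e)=0$ is open in a vector bundle over an open substack of the stack of bundles with determinant $L$, namely in the bundle of $(n-1)$-tuples of sections. By coprimality, a bundle which is not stable has a non-trivial Harder--Narasimhan filtration. The stratum with ranks $n_i$ and degrees $d_i$ has codimension
\[\sum_{i<j}\bigl(n_in_j(g-1)+n_jd_i-n_id_j\bigr)\ge2.\]
If instead $H^1(E_e)\ne0$, then there is a non-zero map $E_e\to\omega$. Its restriction $\beta:\roi^{n-1}\to\omega$ is non-zero, and $\beta_*e=0$ in $\Ext^1(L,\omega)$. For each $\beta$ this imposes $r$ independent linear conditions on $e$. So this locus has codimension at least $r-(n-1)g+1\ge2$.
\end{proof}

By (ii), there are coprime non-zero polynomials $F_1,F_2$ on $Y$ which vanish outside $Y^{\rm s}$. Choose a finite set $S$, consisting of the places above infinity and above finitely many rational primes, so large that the following conditions hold.
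\begin{itemize}
\item The ring $\roi_S$ is principal, and $C$ extends to a smooth arithmetic surface $X\to\Spec\roi_S$. The data $L$ and $\alpha$ extend to $X$, and $M$ extends to a projective fine moduli space for stable bundles on its fibres.
\item The polynomials $F_1,F_2$ are integral. On every fibre they are non-zero and vanish on the non-stable extensions.
\item For every point $z$ of a closed fibre, rational over the residue field, the extensions in (iii) which are not stable bundles lie in the zero set of a non-zero polynomial $F_z$.
\item All these polynomials have degree at most a constant $D$, and all primes outside $S$ have norm greater than $D$.
\item The set $\mc W$ contains a non-empty open set $\prod_{v\in S}\mc W_v\times\prod_{v\notin S}M(K_v)$.
\end{itemize}
The third condition, with a bound on the degree, follows from (iii) because the spaces of extensions form a vector bundle over $X$, in which stability is an open condition.

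Fix a Euclidean norm on $H^0(L\omega)\otimes_{\bb Q}\bb R$, and an $\roi_K$-lattice $V_0\subset H^0(L\omega)$ with $V_0\otimes\roi_S=H^0(X,L\omega)$. By (i), weak approximation and scaling, there is $e^*\in Y^{\rm s}(K)\cap(V_0^\vee)^{n-1}$ with $f(e^*)\in\mc W_v$ for all $v\in S$. Choose an integer $m$, invertible in $\roi_S$, such that the $v$-adic closure of $e^*+m(V_0^\vee)^{n-1}$ lies in $f^{-1}(\mc W_v)$ for every finite $v\in S$.

Let $\mf p\notin S$ be a prime of large norm $q$, and let $z\in X(\roi_K/\mf p)$ have ideal sheaf $I_z$. Let $V_z\subset V_0$ be the sublattice, of index $q$, of sections vanishing at $z$. Grothendieck duality for $X\to\Spec\roi_S$ identifies
\[\Ext^1_X(I_zL,\roi_X^{n-1})=Y_z\otimes\roi_S,\qquad\mbox{where }Y_z=(V_z^\vee)^{n-1}\subset Y,\]
compatibly with passage to the fibres. So each $e\in Y_z$ defines a sheaf $\mc E_e$ on $X$, flat over $\roi_S$. Its fibre at $\mf p$ is an extension of $L(-z)\oplus\roi_z$ by $\roi^{n-1}$.

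Put $\mu=q^{1/r'd}$. If $c_0>0$ is fixed, then $V_0$ has $\ll c_0^{r'd}q$ vectors of length at most $c_0\mu$. The non-zero ones remain non-zero modulo $\mf p$, so each vanishes at $O(1)$ points $z$. By the Weil bound there are at least $q/2$ points $z$. Fixing $c_0$ small enough, we find at least $q/4$ points $z$ for which $V_z$ has no non-zero vector of length at most $c_0\mu$. Call these points {\em good}. For good $z$, the transference theorem shows that $Y_z$ has a $\bb Z$-basis $b_1,\dots,b_l$ of vectors of length $\ll\mu^{-1}$.

To find an extension which is stable on every fibre, we use an elementary sieve.

\begin{lemma}\label{lem_sieve}
Fix $l,D',c,\theta>0$, and let $q$ be large. Let $G\ne0$ be a polynomial over $K$ in $l$ variables, of degree at most $D'$. Let $\mc P$ be a set of primes of norm greater than $D$, whose product has norm at most $q^c$. For each $\mf l\in\mc P$, let $G_{\mf l}\ne0$ be a polynomial over $\roi_K/\mf l$ of degree at most $D$. Then there is $y\in\roi_K^l$, with coordinates of size at most $q^\theta$, such that $G(y)\ne0$ and $G_{\mf l}(y)\ne0$ for all $\mf l\in\mc P$.
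\end{lemma}
\begin{proof}
Let $\mf m$ be the product of the primes in $\mc P$ of norm at most $\theta'\log q$. For small fixed $\theta'$, its norm is at most $q^{\theta/2}$. Choose a class modulo $\mf m$ which satisfies the conditions at these primes. Choose the coordinates of $y$ independently and uniformly, within this class and the given box.

For any other prime $\mf l$, each coordinate lies in a given class modulo $\mf l$ with probability $\ll N\mf l^{-1}+q^{-\theta/2}$. By the Schwartz--Zippel lemma, the same bound holds for the probability that $G_{\mf l}(y)=0$. Similarly $G(y)=0$ with probability $\ll q^{-\theta/2}$. The remaining primes of $\mc P$ have norm $\gg\log q$, and there are $\ll\log q/\log\log q$ of them. So the total probability of failure tends to zero.
\end{proof}

Fix $0<\eta<1$ and put $t=\mu^{1-\eta}$.

\begin{lemma}\label{lem_exist}
If $q$ is large and $z$ is good, then there is $e\in e^*+mY_z$ such that $te=e^*+O(\mu^{-\eta/2})$ at the infinite places, and such that all fibres of $\mc E_e$ are stable bundles.
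\end{lemma}
\begin{proof}
Choose $e_0\in e^*+mY_z$ within $O(\mu^{-1})$ of $e^*/t$. We look for $e=e_0+m\sum y_jb_j$, with $y_j\in\roi_K$ of size at most $\mu^{\eta/2}$. Fix $\theta>0$ with $q^{3\theta}\le\mu^{\eta/2}$.

Let $f_1,f_2,f_z$ be $F_1,F_2,F_z$, written as polynomials in $y$. The affine map $y\mapsto e$ is surjective over $K$, and onto $Y_z/\mf lY_z$ for every $\mf l\notin S$. So $f_1$ and $f_2$ are coprime, $f_z\neq0$, and $f_1$ is non-zero modulo every prime outside $S'=S\cup\{\mf p\}$. The coefficients of $f_1,f_2$ lie in $\roi_{S'}$ and have logarithmic height $O(\log q)$. We apply lemma \ref{lem_sieve} three times.

Firstly, choose $y^0$ with $f_1(y^0)\ne0$ and $f_z(y^0)\ne0$.

Secondly, the cone with vertex $y^0$ over $\{f_1=f_2=0\}$ lies in a hypersurface of bounded degree. Choose $y^1$ off this hypersurface, with $f_1(y^1)$ prime to every $\mf l\notin S'$ which divides $f_1(y^0)$. Now restrict to the line $y=y^0+u(y^1-y^0)$. As polynomials in $u$, $f_1$ and $f_2$ have no common root. The ideal which they generate in $\roi_{S'}[u]$ therefore contains a non-zero constant $R$ of height $O(\log q)$: we may take their resultant, or $f_1$ if it is constant. Evaluating at $u=0$ and $u=1$ shows that $f_1$ remains non-zero modulo every prime outside $S'$, and that $f_z$ remains non-zero.

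Thirdly, choose $u$ such that $f_z(y)\ne0$ and such that $f_1(y)$ is prime to every $\mf l\notin S'$ dividing $R$. Then no prime outside $S'$ divides both $f_1(y)$ and $f_2(y)$. So all closed fibres of $\mc E_e$ are stable bundles, and hence so is the generic fibre. Finally, $y$ has size $O(q^{2\theta})$.
\end{proof}

For such an $e$, the sheaf $\mc E_e$ is a vector bundle on $X$. Put $x_z=f(e)$. This point lies in $\mc W$, since $f(e)=f(te)$ at the infinite places.

\begin{lemma}\label{lem_distinct}
We have
\[h(x_z)\le\Bigl(2n-2(n-1)(1-\eta)\frac r{r'}\Bigr)\log q+O(1).\]
If $q$ is larger than a fixed constant, then $x_z$ determines the closed point $z\in X$.
\end{lemma}
\begin{proof}
We put norms on $H^0(E_e)$, on $\det R\Gamma(E_e)$ and on $\Hom(L,\det E_e)$. For $v\notin S$ we use the model $\mc E_e$. For $v\in S$ we use metrics on the corresponding bundles over $Y^{\rm s}$, evaluated at $e$ if $v$ is finite and at $te$ if $v$ is infinite. These points stay in fixed compact subsets of $Y^{\rm s}(K_v)$. At infinity the norms are transported by the isomorphism $E_e\to E_{te}$ which is the identity on $\roi^{n-1}$ and multiplication by $t^{-1}$ on $L$.

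The family over $Y^{\rm s}$ is $f^*\mc U$ twisted by a line bundle from the base, and $\mc E_e$ is the fibre of the integral universal bundle at $x_z$. So, up to equivalence, our norms are those coming from $\mc U$ at $x_z$, modified by the action of a scalar idele on $E_e$. Such an idele does not affect the right side of (\ref{canonical}).

The exact sequence $0\to\roi^{n-1}\to\mc E_e\to I_zL\to0$ shows that the lines $\Lambda_1$ and $\Lambda_2$ have degrees
\[rd\log t-\log q+O(1)\qquad\mbox{and}\qquad d\log t+O(1).\]
Hence $h(x_z)=2n\log q-2(nr-\chi)d\log t+O(1)$. Since $\chi\le r$ and $d\log t=(1-\eta)(\log q)/r'$, the first assertion follows.

Let $F=K^{n-1}\subset H^0(E_e)$. It has a basis of vectors of height $O(1)$, and all its non-zero vectors have height at least $-O(1)$. If $s\notin F$, then $s$ has a non-zero image $a\in H^0(L)$. The height of $\alpha a$, with respect to the lattice $V_z$, is at most $h(s)+d\log t+O(1)$. On the other hand, a $K$-line of height $h$ contains a non-zero lattice vector of length $\ll e^{h/d}$. As $z$ is good, we conclude that
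\[h(s)\ge d\log\mu-d\log t-O(1)=\eta d\log\mu-O(1).\]

A scalar idele shifts all heights by the same amount. So there is a constant $c_1$ such that, for large $q$, the space $F$ is spanned by the vectors whose height for the norms of $\mc U$ is within $c_1$ of the minimum. Therefore $x_z$ determines both $\mc E_e$ and $F$. It then determines the submodule $\roi_S^{n-1}=F\cap H^0(X,\mc E_e)$, and so the quotient $I_zL$ of $\mc E_e$. This quotient fails to be locally free exactly at $z$.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm_lower}]
Choose $\deg L$ so large, and $\eta$ so small, that lemma \ref{lem_distinct} gives $H(x_z)\le q^{2+\ep}$ for large $q$. Each prime of large norm $q\le B^{1/(2+\ep)}$ then supplies at least $q/4$ points of $\mc W$ of height at most $B$, and all these points are distinct. By the prime ideal theorem their number is $\gg B^{2/(2+\ep)}/\log B$. For large $B$ this exceeds $B^{1-\ep}$.
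\end{proof}

\begin{corollary}
Let $Z\subset M(K)$ be any thin set, for example the set of rational points of a proper closed subvariety. Then
\[\lim_{B\to\infty}\frac{\log\#\{x\in M^{\rm vs}(K)\setminus Z:H(x)\le B\}}{\log B}=1.\]
\end{corollary}
\begin{proof}
A thin set is not dense in $M(\bb A)$ \cite[Thm.~3.5.3]{Serre}. So some non-empty open set $\mc W$ avoids both $Z$ and the rational points outside $M^{\rm vs}$. Now apply theorems \ref{thm_upper} and \ref{thm_lower}.
\end{proof}

\begin{remark}
Peyre's refinement of the conjecture \cite{Peyre95} predicts an asymptotic formula $cB$ outside a thin set. In view of the point counts in \cite{HN}, the constant should be built from the residue of $\zeta_X$ at $2$ and the values $\zeta_X(3),\dots,\zeta_X(n)$, corrected by the contribution of unstable bundles. Such a formula would be a two-dimensional analogue of Siegel's. Our argument does not reach it. The dual of $\Ext^1(A_i,E_{i-1})$ involves a twist by $\omega$, and because of this twist the non-zero frequencies in lemma \ref{lem_poisson} can be as numerous as $B^\ep$. An asymptotic formula along these lines would require cancellation among them.
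\end{remark}

\end{document}
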